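\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cW{\mathcal W}
\def\cB{\mathcal B}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\g{\mathfrak g}
\def\ga{\mathfrak a}
\def\gh{\mathfrak h}
\def\gn{\mathfrak n}
\def\ggl{\mathfrak{gl}}
\def\gsl{\mathfrak{sl}}
\def\gso{\mathfrak{so}}
\def\gsp{\mathfrak{sp}}
\def\ep{\epsilon}
\def\one{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\pagestyle{plain}

\title{Rank-level dualities of $\cW$-algebras of classical types}
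\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Argyres--Douglas theories predict that simple $\cW$-algebras of different ranks are isomorphic when their partitions are complementary in a rectangle, or differ by rows of maximal length. We prove these isomorphisms for all partitions in types $A$, $B$, $C$, and $D$, without assuming that the level is admissible. We treat the rank as a parameter in one step, following Creutzig and Linshaw, and identify both algebras with a single algebra on a truncation curve of the resulting two-parameter family. The identification rests on a slice theorem for free field limits. It shows, in every Lie type, that one collapsing level yields an isomorphism of $\cW$-algebras for each nilpotent orbit in the associated variety. As an application, we obtain infinite families of lisse and rational $\cW$-algebras of type $D$ at non-admissible levels.
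\end{abstract}

\maketitle

\section{Introduction}

A rank-level duality identifies two simple $\cW$-algebras attached to Lie algebras of different ranks. The oldest example, which goes back to \cite{ABS}, relates the principal $\cW$-algebras of $\gsl_n$ and $\gsl_{u-n}$ at the shifted levels $\frac nu$ and $\frac{u-n}{u}$. Linshaw proved it in \cite{L} by placing both algebras on truncation curves of a two-parameter algebra in which the rank varies continuously. Kanade and Linshaw \cite{KL}, and then Creutzig and Linshaw \cite{CL1,CL2}, extended this idea to the other classical types and to cosets of hook-type $\cW$-algebras.

Four-dimensional physics predicts such dualities for arbitrary nilpotent elements. Xie and Yan attached $\cW$-algebras to Argyres--Douglas theories, and deduced conjectural isomorphisms from different descriptions of one theory \cite{XY1,XY2}. See also \cite{LXY}, and \cite{BMSSS} for a systematic account in type $A$. These $\cW$-algebras are in general not quotients of the $\cW_\infty$-algebras of \cite{L,KL}. In this paper we prove the dualities for all nilpotent elements of the classical Lie algebras.

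Fix an integer $u\geq 2$. Let $\g$ be $\gsl_N$ with $N\geq 2$, $\gso_N$ with $N\geq 3$, or $\gsp_N$ with $N\geq 2$ even. Define $k$ by the following values of $k+h^\vee$.
\begin{equation}\label{levels}
\begin{array}{c|ccc}
 & \gsl_N & \gso_N & \gsp_N\\ \hline
u \text{ odd} & N/u & (N-2)/u & (N+2)/(2u)\\
u \text{ even} & N/u & N/u & N/(2u)
\end{array}
\end{equation}
For $\gso_N$ we always use the form $\frac12\tr$, so that $h^\vee=N-2$ also for $N=3$. If $\lambda$ is the Jordan type of a nilpotent element $f_\lambda\in\g$, we write
$$\cB_u(\g,\lambda)=\cW_k(\g,f_\lambda)$$
for the simple $\cW$-algebra at this level. Parts equal to zero are ignored. The two orbits of a very even partition give isomorphic algebras.

The \emph{dual type} of $\gsl$ is $\gsl$. For $u$ odd, $\gso$ and $\gsp$ are dual to each other, and for $u$ even each is dual to itself.

\begin{mainthm}\label{main:intro} (Theorem \ref{main})
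Let $\lambda=(\lambda_1,\dots,\lambda_r)$, with $0\leq\lambda_i\leq u$, be a Jordan type in $\g$. We have the following isomorphisms of vertex operator algebras.
\begin{enumerate}
\item If $[u^a,\lambda]$ is a Jordan type in $\g'$, and $\g'$ has the same type as $\g$, then
$$\cB_u(\g,\lambda)\cong\cB_u(\g',[u^a,\lambda]).$$
\item If $\lambda^c=(u-\lambda_r,\dots,u-\lambda_1)$ is a Jordan type in $\g^c$, and $\g^c$ has the type dual to that of $\g$, then
$$\cB_u(\g,\lambda)\cong\cB_u(\g^c,\lambda^c).$$
\end{enumerate}
\end{mainthm}

There is no coprimality hypothesis, so the levels need not be admissible.

Two families of cases were known. The first is (2) for $r=1$ \cite{L,KL}. The second consists of collapsing levels in the sense of \cite{AKMPP}, where one side is an affine vertex algebra. Arakawa, van Ekeren, and Moreau found many of these at admissible levels by comparing asymptotic data \cite{AvEM}. Adamovi\'c, M\"oseneder Frajria, and Papi treated hook-type and rectangular nilpotents in type $A$, including non-admissible levels \cite{AMP1,AMP2}. Apart from examples of small rank, we know of no earlier proof in which neither side is affine or principal. For nilpotent Slodowy slices, the analogue of (1) is the row removal rule of Kraft and Procesi \cite{KP}, and the analogue of (2) is rectangular symmetry \cite{HL,LiY}.

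As in \cite{CL2}, the two algebras are never compared directly. In one step, following that paper, we regard $V^k(\g)$ as a family in the two parameters $N$ and $k$, and show that \eqref{levels} defines truncation curves of this family. Each side of Main Theorem \ref{main:intro} is then identified with one and the same $\cW$-algebra at a point of the curve with $N$ large.

\subsection{Propagation of collapsing levels}
The tool which makes this identification is valid in all types. Let $S_f$ be the Slodowy slice at $f$, and let $\g^\natural$ be the centralizer of the $\gsl_2$-triple of $f$.

\begin{mainthm}\label{main:prop}
Let $\g$ be a simple Lie algebra, $f\in\g$ nilpotent, and $k$ noncritical. Let $\ga\subseteq\g^\natural$ be a semisimple subalgebra whose currents in $\cW^k(\g,f)$ have a level $\ell$ which is noncritical on each simple factor. Let $A$ be a quotient of $\cW^k(\g,f)$ generated by these currents. Suppose that $p\in S_f$ lies in the associated variety of $A$, and that its orthogonal projection $y$ to $\ga$ is nilpotent. Then $p$ is nilpotent, and
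$$\cW_k(\g,p)\cong\cW_\ell(\ga,y)$$
as vertex operator algebras.
\end{mainthm}

In general $p$ is not conjugate to $f+y$, so this is different from reduction by stages \cite{GJ}. The proof uses a version of the free field limits of \cite{CL1,CL2}, centered at the point $p$. It is modelled on Losev's decomposition theorem for finite $\cW$-algebras \cite{Lo}. Related ideas for vertex algebras appear in \cite{AKM} and, in physics, in \cite{BMR}.

\subsection{Outline}
Section \ref{sec:voa} collects the facts on vertex algebras that we use. Section \ref{sec:two} introduces two auxiliary families of $\cW$-algebras. Section \ref{sec:main} states the main result and gives examples. Section \ref{sec:limits} develops free field limits at a point and proves Main Theorem \ref{main:prop}. Section \ref{sec:proof} proves Main Theorem \ref{main:intro}, and Section \ref{sec:rat} contains the application to rationality.

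\section{Vertex algebras}\label{sec:voa}

A \emph{grading} of a vertex superalgebra $V$ is a decomposition into weights $\Delta\in\frac12\Z$, with $\one$ of weight $0$ and $a_{(n)}b$ of weight $\Delta_a+\Delta_b-n-1$. Negative weights are allowed. We write $R_V=V/\mathrm{span}\{a_{(-2)}b\}$, and $X_V$ for the variety of $\Spec R_V$. If the weights are nonnegative and $V_0=\C\one$, then homogeneous elements strongly generate $V$ exactly when their images generate $R_V$.

\subsection{$\cW$-algebras}
Let $\g$ be semisimple, with a nondegenerate invariant form $(\ |\ )$ identifying $\g$ and $\g^*$. Let $\{e,x,f\}$ be an $\gsl_2$-triple with $[x,e]=e$ and $[x,f]=-f$. Let $\g_j$ be the eigenspaces of $\ad x$, and $S_f=f+\g^e$. Choose a homogeneous basis $\{e_\alpha\}$ of $\g_{>0}$, with structure constants $c_{\alpha\beta}^\gamma$. The BRST complex is
$$C=V^k(\g)\otimes\Phi\otimes\Lambda.$$
Here $\Lambda$ is the $bc$-system with generators $\varphi_\alpha,\varphi^\alpha$ of ghost numbers $-1,1$. The algebra $\Phi$ has even generators $\Phi_\alpha$ for $e_\alpha\in\g_{1/2}$, with $\Phi_{\alpha(0)}\Phi_\beta=-(f|[e_\alpha,e_\beta])$. We set $\Phi_\alpha=0$ for the other $\alpha$. The differential is $d=Q_{(0)}$, where
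\begin{equation}\label{Q}
Q=\sum_\alpha :\mu_\alpha\varphi^\alpha:-\frac12\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma:\varphi_\gamma\varphi^\alpha\varphi^\beta:,\qquad \mu_\alpha=e_\alpha-(f|e_\alpha)+\Phi_\alpha .
\end{equation}

\begin{thm}\label{thm:W} \cite{KRW,KW2,DSK1,Ar}
\begin{enumerate}
\item $Q_{(0)}Q=0$. The algebra $\cW=\cW^k(\g,f)=H(C,d)$ can be realized as a $\g^\natural$-stable vertex subalgebra of $C$, consisting of cocycles of ghost number zero. It is freely generated by one field of weight $1+j$ for each basis vector of $\g^f\cap\g_{-j}$. Restriction to $S_f$, with all generators of $\Phi$ and $\Lambda$ set to zero, identifies $R_\cW$ with $\C[S_f]$.
\item The fields of weight one are currents for $\g^\natural$. Their zero modes give the natural action of $\g^\natural$, their images in $R_\cW$ are the functions $(\xi|\,\cdot\,)$, and their level is
$$k(\xi|\xi')+\tfrac12\tr_\g(\ad\xi\ad\xi')-\tfrac12\tr_{\g^f}(\ad\xi\ad\xi').$$
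\item If $k$ is noncritical, the grading comes from a conformal vector for which all fields of weight one are primary.
\item If $\cV$ is a graded quotient of $V^k(\g)$, then its reduction $H^0_f(\cV)$ is a quotient of $\cW$, and $R_{H^0_f(\cV)}=\C[S_f]\otimes_{\C[\g]}R_\cV$.
\end{enumerate}
\end{thm}

At a noncritical level every ideal of $\cW^k(\g,f)$ is graded, so it has a unique simple quotient $\cW_k(\g,f)$.

\subsection{Conformal vectors}
The next lemma is close to results of Moriwaki \cite{Mo}.

\begin{lemma}\label{lem:conf}
Let $M$ be a simple vertex algebra with conformal vectors $\omega$ and $\omega'$. Assume that for each of them the weights lie in $\frac12\Z_{\geq0}$, the weight zero space is $\C\one$, and the weight one vectors are primary. If $L_0'\omega=2\omega$, then $\omega=\omega'$.
\end{lemma}

\begin{proof}
Put $w=\omega-\omega'$, so that $w_{(0)}=0$. By skew-symmetry, $0=w_{(0)}\omega'=\partial w-\frac12\partial^2L_1'w$. Hence $w=\partial v$, where $v=\frac12L_1'w$ lies in the space $M_1'$ of $L_0'$-weight one. It follows that
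$$L_0=L_0'-v_{(0)},\qquad L_1=L_1'-2v_{(1)}.$$
As $L_0$ and $L_0'$ commute, $v_{(0)}$ is diagonalizable on $M_1'$. Let $J\in M_1'$ satisfy $v_{(0)}J=cJ$. If $c=0$, then $J$ has weight one for both conformal vectors. So $L_1J=L_1'J=0$, and $v_{(1)}J=0$. If $c\neq0$, then $c\,v_{(1)}J=v_{(0)}v_{(1)}J=0$. Thus $v_{(1)}M_1'=0$. Since $M$ is simple and $L_1'M_1'=0$, the pairing $a_{(1)}b$ on $M_1'$ is nondegenerate \cite{LiH,KMP}. Therefore $v=0$.
\end{proof}

\section{Two families of $\cW$-algebras in types $A$, $B$, $C$, and $D$}\label{sec:two}

Let $\g\subseteq\ggl(U)$ be classical, with $\dim U=N$. Put $\eta=0,1,-1$ for $\g=\gsl,\gso,\gsp$. From now on the form on a classical Lie algebra is $\tr$ for $\gsl$, and $\frac12\tr$ for both $\gso$ and $\gsp$. Half the Killing form is then $(N-2\eta)(\ |\ )$, and the shifted level is $\kappa=k+N-2\eta$. For $\gsp$ this is twice the usual shifted level. The table \eqref{levels} becomes
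\begin{equation}\label{curve}
\kappa=\kappa_u(\g):=\frac{N-2\eta\delta}{u},\qquad \delta=\begin{cases}1& u\text{ odd},\\ 0& u\text{ even}.\end{cases}
\end{equation}

Fix a classical Lie algebra $\ga\subseteq\ggl(E)$ as in the introduction, with $\dim E=n$ and invariant $\eta_\ga$. Put $\kappa'=\kappa_u(\ga)$, which is positive. For $l\in\{1,u-1\}$, let
$$U=(E\otimes\C^l)\oplus(F\otimes\C^u),\qquad \dim F=m,$$
where $\C^j$ is the irreducible $\gsl_2$-module of dimension $j$.

If $\ga=\gsl(E)$, let $\g=\gsl(U)$. Otherwise, choose a form on $F$ such that the tensor product forms on the two summands have the same symmetry, and let $\g$ be the Lie algebra preserving their sum. This forces $m$ to be even when the form on $F$ is skew. In all other cases $m$ is arbitrary. We call these values of $m$ \emph{allowed}.

We have $\eta=(-1)^{l-1}\eta_\ga$. So $\g$ has the type of $\ga$ if $l=1$, and the dual type if $l=u-1$. The $\gsl_2$-action gives $f\in\g$ of Jordan type $[u^m,l^n]$, and $\ga\subseteq\g^\natural$. With $\kappa=\kappa_u(\g)$, formula \eqref{curve} gives
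\begin{equation}\label{kappas}
\kappa=m+\kappa'\quad\text{if } l=1,\qquad\qquad \kappa=m+n-\kappa'\quad\text{if } l=u-1.
\end{equation}

\begin{lemma}\label{lem:level}
The currents of $\ga$ in $\cW^k(\g,f)$ have shifted level $\kappa'$.
\end{lemma}

\begin{proof}
The form of $\g$ restricts to $l$ times that of $\ga$. We describe $\g^f$ as an $\ga$-module, up to trivial summands. In type $A$ it consists of $ml$ copies of $E\oplus E^*$ and $l$ copies of $\ggl(E)$. In the other types it consists of $ml$ copies of $E$, $\lceil l/2\rceil$ copies of $\ga$, and $\lfloor l/2\rfloor$ copies of $\ggl(E)/\ga$. The trace forms of the last two modules are $(n\mp2\eta_\ga)\tr_E$. By Theorem \ref{thm:W}(2), the shifted level of $\ga$ is in all cases
$$l(\kappa-m-n)+n-\big(1+(-1)^l\big)\eta_\ga .$$
By \eqref{kappas}, this equals $\kappa'$ for $l=1$, and $-(u-1)\kappa'+u\kappa'=\kappa'$ for $l=u-1$.
\end{proof}

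\section{Main result}\label{sec:main}

\begin{thm}\label{main}
Let $\lambda=(\lambda_1,\dots,\lambda_r)$, with $0\leq\lambda_i\leq u$, be a Jordan type in $\g$. With $\g'$, $\g^c$, and $\lambda^c$ as in Main Theorem \ref{main:intro},
\begin{align}
\cB_u(\g,\lambda)&\cong\cB_u(\g',[u^a,\lambda]),\label{row}\\
\cB_u(\g,\lambda)&\cong\cB_u(\g^c,\lambda^c).\label{dual}
\end{align}
\end{thm}

The examples below use the standard normalization of levels.

\subsection{Special cases of \eqref{row}}
For $\lambda=[1^n]$, the theorem says that $\cB_u(\g',[u^a,1^n])$ is a simple affine vertex algebra. For $\lambda=[s]$ with $2\leq s\leq u$ and $N=au+s$, it gives
$$\cW_{-N+N/u}(\gsl_N,f_{[u^a,s]})\cong\cW_{-s+s/u}(\gsl_s,f_{[s]}).$$

\subsection{Special cases of \eqref{dual}}
For $r=1$ we recover coincidences of principal $\cW$-algebras from \cite{L,KL}; compare the appendices of \cite{CL2}. For $u=5$, $6$, and $5$, respectively, we obtain
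\begin{align*}
\cW_{-12/5}(\gsl_3,f_{[2,1]})&\cong\cW_{-28/5}(\gsl_7,f_{[4,3]}),& c&=-93/5,\\
\cW_{-5/2}(\gsl_3,f_{[2,1]})&\cong\cW_{-15/2}(\gsl_9,f_{[5,4]}),& c&=-26,\\
\cW_{-12/5}(\gsp_4,f_{[2,1,1]})&\cong\cW_{-36/5}(\gso_{11},f_{[4,4,3]}),& c&=-133/5.
\end{align*}
Both levels in the second line are non-admissible.

\subsection{Sketch of proof}
\begin{enumerate}
\item By interpolation in $N$, the algebra $V^k(\g)$ has singular vectors of weight $u$ along the curve \eqref{curve}. Their symbol is $X^u$ up to trace terms.
\item These relations collapse the two families of Section \ref{sec:two} onto their affine subalgebras.
\item We find points $p$ with prescribed projection to $\ga$, compute their Jordan types, and apply Main Theorem \ref{main:prop}.
\end{enumerate}

\section{Free field limits at a point}\label{sec:limits}

\subsection{Families}
We consider $\C[\ep]$-modules graded by \emph{weight} and \emph{degree}, where $\ep$ has weight $0$ and degree $1$. The $n$-th products are $\C[\ep]$-bilinear, add degrees, and act on weights as usual. The \emph{order} of an element is twice its weight minus its degree. Thus $\ep$ has order $-1$, and the order of $a_{(n)}b$ is the sum of the orders of $a$ and $b$, minus $2n+2$.

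\begin{defn}
A \emph{family} is such a module $A$ with the following properties.
\begin{enumerate}
\item $A$ is torsion-free, and each bigraded component of $A$ is the inverse limit of the corresponding components of the $A/\ep^jA$.
\item Each $A/\ep^jA$ is a vertex superalgebra.
\item The limit $\bar A=A/\ep A$ is nonzero, and is strongly generated by a finite-dimensional graded space $T_A$ of elements of order one.
\end{enumerate}
\end{defn}

The space $T_A$ is the whole order one component of $\bar A$. Comparing orders gives
$$a_{(n)}b=\delta_{n,0}\langle a,b\rangle\one,\qquad a,b\in T_A,\ n\geq0,$$
for a bilinear form on $T_A$. Homomorphisms of families preserve both gradings. By completeness and torsion-freeness, a homomorphism which is surjective or bijective modulo $\ep$ is itself surjective or bijective.

Let $V$ be a graded, strongly finitely generated vertex superalgebra. A \emph{point} of $V$ is an algebra homomorphism $p:R_V\to\C$ which vanishes in nonzero weights. For homogeneous $a\in V$, set
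$$\tilde a=\ep^{2\Delta_a-1}\big(a-p(a)\one\big)\in V[\ep,\ep^{-1}],$$
where $V$ is placed in degree zero. This element has order one. For $n\geq0$ we have
\begin{equation}\label{tilde}
\begin{gathered}
\widetilde{\partial a}=\ep^2\partial\tilde a,\qquad
\widetilde{:ab:}=p(a)\tilde b+p(b)\tilde a+\ep:\tilde a\tilde b:,\\
\tilde a_{(n)}\tilde b=\ep^{2n}\big(p(a_{(n)}b)\one+\ep\,\widetilde{a_{(n)}b}\big).
\end{gathered}
\end{equation}
Let $V_p$ be the vertex algebra over $\C[\ep]$ generated by all $\tilde a$, and let $\hat V_p$ be its $\ep$-adic completion in each bidegree. Since $V_p$ is the Rees module of an exhaustive filtration of $V$, we have $V_p/(\ep-1)V_p=V$.

\begin{lemma}\label{lem:family}
$\hat V_p$ is a family. Its space $T$ is a quotient of the cotangent space of $R_V$ at $p$, and $\langle\tilde a,\tilde b\rangle=p(a_{(0)}b)$. A homomorphism preserving weights and points induces a homomorphism of families, and surjections induce surjections.
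\end{lemma}

\begin{proof}
By the last formula of \eqref{tilde}, $V_p$ is spanned over $\C[\ep]$ by the monomials $\tilde a^1_{(-n_1)}\cdots\tilde a^s_{(-n_s)}\one$ with all $n_i\geq1$. The $\ep$-linear extension of $p$ kills those with $s\geq1$. So $p(V_p)=\C[\ep]$, and $\one\notin\ep V_p$. By the first two formulas, $\tilde a$ modulo $\ep$ depends only on the differential of $a$ at $p$. The remaining claims are immediate.
\end{proof}

\subsection{Slices}
In this subsection all families are purely even. A \emph{frame} in $A$ is a graded subspace $P\subseteq A$ of elements of order one, such that $a_{(n)}b=\delta_{n,0}\langle a,b\rangle\one$ holds in $A$ for $a,b\in P$ and $n\geq0$, with a nondegenerate form. It generates a $\beta\gamma$-system $\cS(P)$, and it embeds in $T_A$. The frame is \emph{maximal} if its image is a complement to the radical of $T_A$.

For $a\in P$ and $n\geq0$, the operator $a_{(n)}$ lowers order by $2n+1$. The orders in $A/\ep^jA$ are bounded below. So the usual structure theorem for modules over a Weyl algebra gives
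\begin{equation}\label{split}
A/\ep^jA=\cS(P)\otimes B/\ep^jB,\qquad B=\mathrm{Com}(P,A).
\end{equation}
Here $B$ is a family, and $T_B=P^\perp\subseteq T_A$.

\begin{lemma}\label{lem:darboux}
\begin{enumerate}
\item Every nondegenerate graded subspace of $T_A$ lifts to a frame.
\item Any two maximal frames are related by an automorphism of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\subseteq T_A$ be nondegenerate and graded, with homogeneous bases satisfying $\langle q_i,q^j\rangle=\delta_{ij}$. As in \eqref{split}, $\bar A=\cS(P)\otimes\mathrm{Com}(P,\bar A)$. We use the exactness of the variational complex (see \cite{DSK2}), whose proof we recall in the form needed.

Let $\tilde K^s$ be the space of multilinear maps $\gamma:P^s\to\bar A[\lambda_1,\dots,\lambda_s]$ which are skew under simultaneous permutations of the arguments and the $\lambda_i$. Define
\begin{align*}
(\mathsf d\gamma)_{\lambda_0,\dots,\lambda_s}(a_0,\dots,a_s)&=\sum_i(-1)^i\big[a_{i\,\lambda_i}\,\gamma_{\dots\hat\lambda_i\dots}(\dots\hat a_i\dots)\big],\\
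(\mathsf h\gamma)_{\lambda_2,\dots,\lambda_s}(a_2,\dots,a_s)&=\sum_{i}\sum_{n\geq0}q^i_{(-n-1)}\,\partial_{\lambda_1}^n\gamma_{\lambda_1,\dots,\lambda_s}(q_i,a_2,\dots,a_s)\big|_{\lambda_1=0}.
\end{align*}
Then $\mathsf d$ is the de Rham differential in the variables $q^i_{(-n-1)}$, and $\mathsf h$ is contraction with the Euler vector field. So $\mathsf d\mathsf h+\mathsf h\mathsf d=\mathsf N+s$ on $\tilde K^s$, where $\mathsf N$ is the polynomial degree in these variables. Both $\mathsf d$ and $\mathsf h$ commute with $D=\partial+\sum_i\lambda_i$. Hence the complex $K=\tilde K/D\tilde K$ is exact in degrees $s\geq1$, compatibly with the bigrading.

Eliminating $\lambda_s$, we have $K^0=\bar A/\partial\bar A$ and $K^1=\Hom(P,\bar A)$, while $K^2$ consists of the skew-symmetric $\lambda$-brackets on $P$ with values in $\bar A$. The first two differentials are
$$(\mathsf dw)(a)=-w_{(0)}a,\qquad(\mathsf d\phi)_\lambda(a,b)=[a_\lambda\phi(b)]+[\phi(a)_\lambda b].$$

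(1) Let $\iota:P\to A$ be a homogeneous lift with
$$[\iota(a)_\lambda\iota(b)]\equiv\langle a,b\rangle\one+\ep^j\omega_\lambda(a,b)\pmod{\ep^{j+1}},\qquad j\geq1.$$
Skew-symmetry and the Jacobi identity say that $\omega\in K^2$ and $\mathsf d\omega=0$. Write $\omega=\mathsf d\phi$. Then $\iota-\ep^j\phi$ satisfies the frame relations modulo $\ep^{j+1}$. These corrections converge.

(2) Let the images of the two frames in $T_A$ be $P$ and $\{a+\rho(a)\mid a\in P\}$, where $\rho$ takes values in the radical. The radical is central in $\bar A$. Choose $w\in A$ of weight one and degree zero lifting $-\sum_i:q^i\rho(q_i):$. On $T_A$, the operator $w_{(0)}$ sends $a\in P$ to $\rho(a)$ and kills the radical. So the derivation $w_{(0)}$ is locally nilpotent on $\bar A$, and hence on each $A/\ep^jA$. After applying $\exp(w_{(0)})$, we may assume that the frames are the images of two lifts $\iota,\iota'$ of the same $P$.

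Suppose that $\iota'\equiv\iota+\ep^j\phi$ modulo $\ep^{j+1}$, with $j\geq1$. Then $\mathsf d\phi=0$, so $\phi=\mathsf dw$ for some $w$. The automorphism $\exp(\ep^jw_{(0)})$ carries $\iota'$ to $\iota$ modulo $\ep^{j+1}$. The composite of these automorphisms converges.
\end{proof}

\begin{defn}
The \emph{slice} $\Sigma(A)$ is the commutant of a maximal frame in $A$. By Lemma \ref{lem:darboux} it is well defined up to isomorphism. We write $\Sigma(V,p)=\Sigma(\hat V_p)$.
\end{defn}

\begin{cor}\label{cor:slice}
\begin{enumerate}
\item If $P$ is any frame in $A$, then $\Sigma(A)\cong\Sigma(\mathrm{Com}(P,A))$.
\item A surjection $A\to A'$ of families induces a surjection $\Sigma(A)\to\Sigma(A')$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), the sum of $P$ and a maximal frame of its commutant is a maximal frame of $A$. For (2), the map $T_A\to T_{A'}$ is surjective, and it preserves the forms because $\one\neq0$ in $\bar A'$. So a maximal frame maps isomorphically onto a maximal frame. Now use \eqref{split}.
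\end{proof}

\subsection{Slices and quantum Hamiltonian reduction}
Let $\g$ be semisimple with an $\gsl_2$-triple $\{e,x,f\}$. Let $z\in\g^\natural$ be semisimple, with $\ad z$ having eigenvalues in $\frac12\Z$. Grade $V^k(\g)$ by giving $\xi$ the weight $1-j$ when $[x+z,\xi]=j\xi$. Grade $\cW^k(\g,f)$ by its usual weight minus $z_{(0)}$. Then an element $p\in S_f$ is a point of either algebra exactly when $[x+z,p]=-p$.

\begin{prop}\label{prop:brst}
For every such $p$, we have $\Sigma(V^k(\g),p)\cong\Sigma(\cW^k(\g,f),p)$.
\end{prop}

\begin{proof}
Choose the $e_\alpha$ to be eigenvectors of $\ad(x+z)$, with eigenvalues $j_\alpha$. Give $\Phi_\alpha$ and $\varphi_\alpha$ the weight $1-j_\alpha$, and $\varphi^\alpha$ the weight $j_\alpha$. This grades $C$ so that $Q$ has weight one, and it induces the above grading of $\cW=\cW^k(\g,f)$. Extend $p$ by zero on the generators of $\Phi$ and $\Lambda$. By Theorem \ref{thm:W}(1), the restriction of this point to $\cW$ is $p\in S_f$.

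\emph{A frame.} Put $Y=V^k(\g)\otimes\Phi$. The rescaled generators of $\Phi$ and $\Lambda$ satisfy the original relations, and
$$\tilde\xi_{(0)}\tilde\xi'=(p|[\xi,\xi'])\one+\ep\,\widetilde{[\xi,\xi']},\qquad\tilde\xi_{(1)}\tilde\xi'=\ep^2k(\xi|\xi')\one .$$
By the PBW theorem, the limit of $\hat Y_p$ is freely generated by $T=\g\oplus\g_{1/2}$. The radical of $T$ is $\g^p$. Since the generators of $\Phi$ form a frame, Corollary \ref{cor:slice}(1) gives $\Sigma(\hat Y_p)\cong\Sigma(V^k(\g),p)$.

Each $\mu_\alpha$ vanishes on $S_f$. Also $\mu_{\alpha(0)}\mu_\beta=\sum_\gamma c_{\alpha\beta}^\gamma\mu_\gamma$. So the $\tilde\mu_\alpha$ span an isotropic subspace $L\subseteq T$. It meets the radical trivially: the lowest $x$-component of an element of $\g_{>0}\cap\g^p$ commutes with $f$, and is therefore zero.

Choose a graded isotropic subspace $L'$ dual to $L$, and lift $L\oplus L'$ to a frame $P$ of $\hat Y_p$. Let $B$ be its commutant. The limit $\bar B$ is freely generated by $P^\perp\cong L^\perp/L$, whose dimension is
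$$\dim\g+\dim\g_{1/2}-2\dim\g_{>0}=\dim\g^f .$$
By Corollary \ref{cor:slice}(1), it suffices to prove that $B\cong\hat\cW_p$.

\emph{Linearizing the differential.} By \eqref{split}, $\hat C=\hat C_p$ is the completion of $\cS(P)\otimes\Lambda\otimes B$. Let $\mu_\alpha'\in P$ be the lift of $\tilde\mu_\alpha$, and put
$$Q^0=\sum_\alpha:\mu_\alpha'\tilde\varphi^\alpha:,\qquad d^0=Q^0_{(0)}.$$
We have $:\mu_\alpha\varphi^\alpha:\ =\ :\tilde\mu_\alpha\tilde\varphi^\alpha:$, and each cubic term of \eqref{Q} is $\ep$ times the same term in the rescaled fields. Thus $Q\in C_p$, and $Q\equiv Q^0$ modulo $\ep$.

The operator $d^0$ kills $B$. On $\cS(P)\otimes\Lambda$ it is a Koszul differential: it maps the span of the $\tilde\varphi_\alpha$ isomorphically to that of the $\mu_\alpha'$, and the lift of $L'$ isomorphically to the span of the $\tilde\varphi^\alpha$. The Koszul homotopy commutes with $\partial$. Hence $H(\hat C,d^0)=B$, and the $d^0$-cohomology of $\bar C/\partial\bar C$ vanishes in nonzero ghost number. Here $\bar C=\hat C/\ep\hat C$.

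We claim that $d$ is conjugate to $d^0$. Suppose that a conjugate $Q'$ of $Q$ satisfies $Q'\equiv Q^0+\ep^jR$ modulo $\partial\hat C$, for some $j\geq1$. From $Q'_{(0)}Q'=0$ we get
$$2\ep^jd^0R\in\partial\hat C+\ep^{j+1}\hat C.$$
Since $\bar C$ is freely generated, $\partial$ is injective on it in ghost number two. So we may divide by $\ep^j$, and $d^0R\in\partial\bar C$ in the limit. Therefore $R\equiv d^0w$ modulo $\partial\hat C+\ep\hat C$, for some homogeneous $w$ of ghost number zero. Then
$$\exp(\ep^jw_{(0)})Q'\equiv Q^0\pmod{\partial\hat C+\ep^{j+1}\hat C}.$$
Iterating, we obtain an automorphism of $\hat C$ which is the identity modulo $\ep$ and carries $Q$ to $Q^0$ plus a total derivative. It conjugates $d$ to $d^0$. Hence $H(\hat C,d)\cong B$.

\emph{Comparison with $\cW$.} Since $\cW$ consists of cocycles, we obtain a homomorphism $\hat\cW_p\to H(\hat C,d)\cong B$. Modulo $\ep$, it sends $\tilde a$ to the class in $L^\perp/L$ of the differential of $a\in C$ at $p$. The elements of $L$ vanish on the tangent space of $S_f$. So restricting this class to $S_f$ gives back the differential of $a\in\C[S_f]$. The map $T_p^*S_f\to L^\perp/L$ is therefore injective, and it is bijective by dimension.

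The limit of $\hat\cW_p$ is spanned by ordered monomials in a basis of $T_p^*S_f$ and its derivatives. These monomials map to a basis of $\bar B$. So the homomorphism is bijective modulo $\ep$, and is an isomorphism.
\end{proof}

Take $p=f$, and denote this point of $\cW^k(\g,f)$ by $o$. It kills all elements of positive conformal weight, so the form on $T$ is zero. Hence, for every $z$,
\begin{equation}\label{origin}
\Sigma(V^k(\g),f)\cong\widehat{\cW^k(\g,f)}_o .
\end{equation}

\subsection{Proof of Main Theorem \ref{main:prop}}
Complete $y$ to an $\gsl_2$-triple in $\ga$, with semisimple element $z$ satisfying $[z,y]=-y$. Grade $\cW^k(\g,f)$, $A$, and $V^\ell(\ga)$ by the usual weight minus $z_{(0)}$. The algebra $R_A$ is generated by $\ga$, and $p$ vanishes on the generators of nonzero weight. So $p$ is a point of $A$, and it pulls back to points of $\cW^k(\g,f)$ and $V^\ell(\ga)$. In particular $[x+z,p]=-p$, so $p$ is nilpotent.

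By the graded Jacobson--Morozov theorem, there is an $\gsl_2$-triple $\{e',x',p\}$ in $\g$ which commutes with $z'=x+z-x'$. Let
$$W'=\cW^\ell(\ga,y),\qquad W''=\cW^k(\g,p).$$
We give $W'$ its usual grading, and $W''$ the usual weight minus $z'_{(0)}$. Since $x'+z'=x+z$, Proposition \ref{prop:brst} and \eqref{origin} give
$$\Sigma(\cW^k(\g,f),p)\cong\Sigma(V^k(\g),p)\cong\hat W''_o,\qquad\Sigma(V^\ell(\ga),y)\cong\hat W'_o .$$
By Corollary \ref{cor:slice}(2), the family $S=\Sigma(A,p)$ is a quotient of both $\hat W'_o$ and $\hat W''_o$.

We now remove the completions. The nonzero weights of $W'$ are at least one, so $W'_o$ lives in nonnegative degrees. Thus $\ep^jW'_o$ vanishes in degrees less than $j$, and $\hat W'_o=W'_o$. It follows that $S$ is a vertex algebra over $\C[\ep]$ living in nonnegative degrees. The map $W''_o\to S$ is surjective modulo every power of $\ep$, and is therefore surjective.

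Setting $\ep=1$, we see that $S/(\ep-1)S$ is a quotient of both $W'$ and $W''$. It is nonzero, because $S$ is nonzero and graded by degree. Each of $W'$ and $W''$ has a unique simple quotient, so $\cW_k(\g,p)\cong\cW_\ell(\ga,y)$ as vertex algebras.

This isomorphism preserves the chosen gradings, and the conformal vector of $W''$ has weight two. By Theorem \ref{thm:W}(3) and Lemma \ref{lem:conf}, it preserves the conformal vectors. \qed

\section{Proof of main result}\label{sec:proof}

\subsection{Step 1: The truncation curve}
Let $\g\subseteq\ggl(U)$ be classical, let $G$ be $\mathrm{GL}(U)$, $\mathrm O(U)$, or $\mathrm{Sp}(U)$, and let $\kappa=\kappa_u(\g)$. Let $M=\g$, except when $\eta\neq0$ and $u$ is even. In that case let $M$ be the space of traceless self-adjoint endomorphisms of $U$. In all cases $M$ contains the traceless part of $X^u$, for $X\in\g$.

\begin{lemma}\label{lem:sing}
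For all sufficiently large $N$, there is a nonzero $G$-equivariant map $v:M\to V^k(\g)_u$ such that $\xi_{(j)}v(M)=0$ for all $\xi\in\g$ and $j\geq1$.
\end{lemma}

\begin{proof}
We first treat admissible levels $k=-h^\vee+\frac bq$. Let $r^\vee$ be the lacity, $h$ the Coxeter number, and $\theta,\theta_s$ the highest root and highest short root. By \cite{KW1} (see also \cite[Section 2]{CL2}), $V^k(\g)$ has a singular vector
\begin{itemize}
\item of highest weight $(b-h^\vee+1)\theta$ and conformal weight $q(b-h^\vee+1)$, if $\gcd(q,r^\vee)=1$;
\item of highest weight $(b-h+1)\theta_s$ and conformal weight $\frac q{r^\vee}(b-h+1)$, otherwise.
\end{itemize}
This proves the lemma for $\gsl_N$ when $\gcd(N,u)=1$. It also proves it for $\gso_N$ when $N$ is odd and $\gcd(N-2\delta,u)=1$. There $b=h^\vee$ for $u$ odd and $b=h+1$ for $u$ even, and $\mathrm O_N$-equivariance is automatic because $-1$ acts trivially. In each type we have infinitely many $N$.

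Now replace $N$ by a variable $t$, and work in Deligne's category $\mathrm{Rep}(\mathrm{GL}_t)$ or $\mathrm{Rep}(\mathrm O_t)$ over $\C[t,t^{-1}]$ \cite{De}. Morphisms between tensor powers form free modules with bases of walled Brauer or Brauer diagrams. For fixed tensor powers and large $N$, setting $t=N$ gives exactly the $\mathrm{GL}_N$- or $\mathrm O_N$-equivariant maps. Setting $t=-N$ in $\mathrm{Rep}(\mathrm O_t)$, with $U$ odd, gives exactly the $\mathrm{Sp}_N$-equivariant maps. The last specialization replaces $\tr$ by $-\tr$ and $\kappa$ by $-\kappa$, so it takes the orthogonal curve \eqref{curve} to the symplectic one.

The modules $\g$ and $M$ are objects of this category. So are the weight spaces $V_w$ of $V^k(\g)$, which we identify with sums of products of symmetric powers of $\g$ by symmetrization. The maps $\g\otimes V_w\to V_{w-j}$ given by $\xi_{(j)}$ are built from the bracket, the form, and permutations, with coefficients polynomial in $k$. Substituting for $k$ the linear function of $t$ given by \eqref{curve}, we obtain a map
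$$\Hom(M,V_u)\longrightarrow\bigoplus_{j=1}^u\Hom(\g\otimes M,V_{u-j})$$
of free $\C[t,t^{-1}]$-modules of finite rank. It fails to be injective at infinitely many values of $t$. So all its maximal minors vanish, and it fails to be injective at every $t\neq0$.
\end{proof}

We next compute the symbol of $v$. The use of the Sugawara operator $L_{-1}$ for such a purpose is taken from \cite{AJM}. The resulting equation is familiar from singular polynomials \cite{Du} and twisted periods; see also \cite{AY}. We claim no novelty for the singular vectors themselves.

\begin{lemma}\label{lem:symbol}
Let $N$ be large, and identify $M$ with $M^*$ by the trace form. After rescaling $v$, its image in $R_{V^k(\g)}=\C[\g]$ is a polynomial map $\sigma:\g\to M$ of the form
\begin{equation}\label{sigma}
\sigma(X)=X^u-\frac1\kappa\sum_{s=0}^{u-1}\frac{\tr X^{s+1}}{s+1}\,X^{u-1-s}+\cdots.
\end{equation}
Each omitted term is a power of $X$ times a product of at least two traces of positive powers of $X$.
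\end{lemma}

\begin{proof}
Let $\{\xi_a\}$ and $\{\xi^a\}$ be dual bases of $\g$. The Sugawara formula for $L_{-1}$ gives
\begin{equation}\label{KZ}
\kappa\,\partial v(y)=\sum_a\xi_{a(-1)}v([\xi^a,y]),\qquad y\in M.
\end{equation}
Let $\bar v$ be the leading PBW symbol of $v$, of degree $d$. It is a polynomial map $\g[[\zeta]]\to M^*$ which is equivariant for $\g[[\zeta]]$, acting on $M^*$ by evaluation at $\zeta=0$. Let $\phi$ be its restriction to $\gh[[\zeta]]$, where $\gh$ is the diagonal Cartan subalgebra. Then $\phi$ takes values in the zero weight space. It is nonzero, because a generic element of $\g[[\zeta]]$ is conjugate into $\gh[[\zeta]]$.

Choose root vectors with $(e_\alpha|f_\alpha)=1$, and put $h_\alpha=[e_\alpha,f_\alpha]$. For $y\in M^\gh$, let $g_{\alpha,n}$ be the restriction to $\gh[[\zeta]]$ of $\partial\bar v([e_\alpha,y])/\partial e_{\alpha(-n)}$. Equivariance under $f_{\alpha(j)}$ gives
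$$-\sum_{n>j}h_{\alpha(j-n)}\,g_{\alpha,n}=\delta_{j,0}\,\phi([f_\alpha,[e_\alpha,y]]),\qquad j\geq0.$$
By descending induction, $g_{\alpha,n}=0$ for $n\geq2$. Therefore $-h_{\alpha(-1)}g_{\alpha,1}=\phi([f_\alpha,[e_\alpha,y]])$.

Identify $V^k(\g)$ with the enveloping algebra $\mathcal U$ of the negative modes. Let $\chi$ be the projection to the Cartan part along $\hat\gn^+\mathcal U+\mathcal U\hat\gn^-$, where $\hat\gn^\pm$ are spanned by the negative modes of the $e_\alpha$ and the $f_\alpha$, respectively. This projection commutes with $\partial$. Apply it to \eqref{KZ}, with $y\in M^\gh$. Only the terms
$$\chi\big(f_{\alpha(-1)}v([e_\alpha,y])\big)=\chi\big([f_{\alpha(-1)},v([e_\alpha,y])]\big)$$
survive. The component of degree $d$ of such a term is $-\sum_nh_{\alpha(-n-1)}g_{\alpha,n}$. Hence
\begin{equation}\label{ODE}
\kappa\,\partial\phi(y)=\sum_{\alpha>0}\frac{\partial h_\alpha}{h_\alpha}\,\phi([f_\alpha,[e_\alpha,y]]).
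\end{equation}

Suppose that $\phi$ involved derivatives of the Cartan variables, of highest order $j\geq1$. Then the left side of \eqref{ODE} would involve derivatives of order $j+1$ for some $y$, and the right side would not. So $\phi$ involves no derivatives, and $d=u$. Thus $\bar v$ is the image $\sigma$ of $v$ in $\C[\g]$. By the first fundamental theorem for matrix concomitants \cite{Pr}, $\sigma(X)$ is a combination of powers of $X$ whose coefficients are polynomials in the $p_j=\tr X^j$.

Write $X=\mathrm{diag}(x_i)$ and $\sigma(X)=\mathrm{diag}(\sigma_i)$. If $\eta\neq0$, let $\bar\imath$ be the index paired with $i$, so that $x_{\bar\imath}=-x_i$. Inserting the standard root vectors in \eqref{ODE} gives, for $i\neq\bar\imath$,
\begin{equation}\label{ODE2}
\kappa\,d\sigma_i=\sum_{j\neq i}(\sigma_i-\sigma_j)\,d\log(x_i-x_j)-\eta(\sigma_i-\sigma_{\bar\imath})\,d\log x_i .
\end{equation}
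In type $A$ this holds for all $i$, without the last term.

Let $X^0\in\gh$ have as eigenvalues the $N$-th roots of unity. For $\gso_N$ with $N$ odd, take instead $0$ and the $(N-1)$-th roots of unity. Then $X^0$ is regular, and $p_1,\dots,p_u$ vanish at $X^0$. If the coefficient of $X^u$ in $\sigma$ were zero, then $\sigma(X^0)=0$. The linear system \eqref{ODE} would then force $\phi=0$. So we may assume that this coefficient is $1$.

Let $c_s/(s+1)$ be the coefficient of $p_{s+1}X^{u-1-s}$ in $\sigma$. At $X^0$, equation \eqref{ODE2} reads
$$\kappa u\,x_i^{u-1}dx_i+\kappa\sum_sc_s\,x_i^{u-1-s}\frac{dp_{s+1}}{s+1}=(N-2\eta\delta)\,x_i^{u-1}dx_i-\sum_sx_i^{u-1-s}\frac{dp_{s+1}}{s+1}.$$
The first terms on the two sides cancel by \eqref{curve}. The $x_i$ are distinct and $N$ is large, so $(\kappa c_s+1)\,dp_{s+1}=0$ at $X^0$ for each $s$. Finally, $dp_{s+1}$ is nonzero at $X^0$ unless $p_{s+1}$ vanishes identically on $\g$. This proves \eqref{sigma}.
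\end{proof}

Let $\cV$ be the quotient of $V^k(\g)$ by the ideal generated by $v(M)$. This ideal is spanned by products of negative modes applied to $v(M)$. So $R_\cV$ is the quotient of $\C[\g]$ by the components of $\sigma$.

\subsection{Step 2: Collapsing}
Let $\ga\subseteq\g$ and $f$ be as in Section \ref{sec:two}, with $m$ allowed and large. Put $A=H^0_f(\cV)$. By Theorem \ref{thm:W}(4), $A$ is a quotient of $\cW^k(\g,f)$, and $R_A=\C[S_f]/(\sigma)$. By \eqref{sigma},
\begin{equation}\label{inX}
\{X\in S_f\mid X^u=0\}\subseteq X_A .
\end{equation}

\begin{lemma}\label{lem:collapse}
$A$ is strongly generated by the currents of $\ga$.
\end{lemma}

\begin{proof}
The algebra $R_A$ is positively graded, with vertex $f$. By Nakayama's lemma and Theorem \ref{thm:W}(2), it suffices to show that the tangent space $\g^e\cap\ker d\sigma_f$ is contained in $\ga$. This space is graded by $\ad x$. Let $Y$ be an element of degree $s\geq0$ in it, and put
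$$\Theta(Y)=\sum_{i=0}^{u-1}f^iYf^{u-1-i}.$$
If $s$ is not an integer, or if $s=0$, the trace terms of \eqref{sigma} do not contribute, and $\Theta(Y)=0$.

Otherwise $1\leq s\leq u-1$, and
\begin{equation}\label{tangent}
\Theta(Y)=\frac\tau\kappa f^{u-1-s},\qquad\tau=\tr(f^sY).
\end{equation}
Decompose $U$ into irreducible $\gsl_2$-modules. Let $f_i$ and $Y_i$ be the diagonal blocks of $f$ and $Y$, and put $\tau_i=\tr(f_i^sY_i)$, so that $\tau=\sum_i\tau_i$. The Cayley--Hamilton theorem for $f_i+\varepsilon Y_i$, to first order in $\varepsilon$, shows that the $i$-th diagonal block of $\Theta(Y)$ is $\tau_if_i^{u-1-s}$. By \eqref{tangent}, $\tau_i=\tau/\kappa$ for all blocks of size $u$ or $u-1$. Also $\tau_i=0$ for blocks of size $1$.

Summing over the blocks, we get $\kappa\tau=m\tau$ if $l=1$, and $\kappa\tau=(m+n)\tau$ if $l=u-1$. By \eqref{kappas} and $\kappa'\neq0$, we have $\tau=0$. Thus $\Theta(Y)=0$ in every case.

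Regard $U$ as a module over $R=\C[w]/(w^u)$, with $w$ acting by $f$, and let $J_a=R/(w^a)$. The kernel of $\Theta$ on $\ggl(U)$ is the space of first order deformations of this module structure. The space $\ggl(U)^e$ is a complement to the space $[\ggl(U),f]$ of trivial deformations. Hence
$$\ker\Theta\cap\ggl(U)^e\cong\Ext^1_R(U,U).$$
The module $J_u$ is projective and injective, and $\Ext^1_R(J_l,J_l)=\C$ for $l=1$ and $l=u-1$. So this space has dimension $n^2$. It contains $\ggl(E)\otimes1$, on which $\Theta(Y)=uf^{u-1}Y=0$, and therefore equals it. Its intersection with $\g$ is $\ga$.
\end{proof}

\subsection{Step 3: Jordan types}
Let $y\in\ga$ be nilpotent, of Jordan type $\lambda$ with exactly $r$ nonzero parts $\lambda_1,\dots,\lambda_r\leq u$.

\begin{lemma}\label{lem:points}
There is a point $p\in X_A$ whose projection to $\ga$ is a nonzero multiple of $y$, and whose Jordan type is
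$$[u^m,\lambda]\ \text{ if } l=1,\qquad\qquad[u^{m+n-r},u-\lambda_r,\dots,u-\lambda_1]\ \text{ if } l=u-1.$$
\end{lemma}

\begin{proof}
By \eqref{inX}, it suffices to find such an element $p\in S_f$. For $l=1$, take $p=f+y$.

Let $l=u-1$, and let $e_l,f_l$ denote the action of $e,f$ on $\C^l$. Every monic polynomial of degree $l$ is the characteristic polynomial of a unique matrix $f_l+\sum_{s=0}^{l-1}b_se_l^s$. Choose the $b_s$ so that this polynomial is $(w^u-1)/(w-1)$. Taking traces gives $b_0=-1/l$. Set
$$p=f+\sum_{s=0}^{l-1}b_s\,y^{s+1}\otimes e_l^s .$$
Each summand $y^{s+1}\otimes e_l^s$ is traceless and commutes with $e$. It is also skew-adjoint when $\eta\neq0$. So $p\in S_f$, and its projection to $\ga$ is $b_0y$.

By homogeneity, the matrix $f_l+\sum_sb_s\nu^{s+1}e_l^s$ over $\C[\nu]$ has characteristic polynomial
$$P=\frac{w^u-\nu^u}{w-\nu}.$$
The highest weight vector of $\C^l$ is a cyclic vector for it. Hence a Jordan block of $y$ of size $a$ contributes to $p$ the operator of multiplication by $w$ on $\C[\nu,w]/(\nu^a,P)$. This space has dimension $a(u-1)$.

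Since $a\leq u$, it equals $Z/PZ$, where $Z=\C[\nu,w]/(\nu^a,w^u)$ is a free $R$-module of rank $a$. The submodule $PZ$ has dimension $a$. It is cyclic over $R$, because $(w-\nu)P=0$ in $Z$. So $PZ\cong J_a$, and its injective hull is a free direct summand of $Z$ of rank one. Therefore
$$Z/PZ\cong R^{a-1}\oplus J_{u-a}.$$
Summing over the blocks of $y$, and adding the $m$ blocks of size $u$ from $F\otimes\C^u$, gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{lem:level}, \ref{lem:collapse}, and \ref{lem:points}, Main Theorem \ref{main:prop} applies. For all sufficiently large allowed $m$, it gives
\begin{align}
\cB_u(\ga,\lambda)&\cong\cB_u(\g_1,[u^m,\lambda]),\label{seed1}\\
\cB_u(\ga,\lambda)&\cong\cB_u(\g_2,[u^{m+n-r},u-\lambda_r,\dots,u-\lambda_1]).\label{seed2}
\end{align}
Here $\g_1$ has the type of $\ga$, and $\g_2$ has the dual type. Note that $m$ is allowed in \eqref{seed1} exactly when $[u^m,\lambda]$ is a Jordan type of the same type as $\ga$.

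By \eqref{seed1}, both sides of \eqref{row} are isomorphic to the algebra attached to $[u^{a+m},\lambda]$, for $m$ large and even. This proves \eqref{row}.

For \eqref{dual}, apply \eqref{seed2} to the nonzero parts of $\lambda$. For $m$ large, the partition on the right is obtained from $\lambda^c$ by adding parts equal to $u$. So by \eqref{row}, the right side of \eqref{seed2} is isomorphic to $\cB_u(\g^c,\lambda^c)$.
\end{proof}

\section{Rationality results}\label{sec:rat}

Theorem \ref{main} transports rationality from small rank to large rank. Since $\gso_4\cong\gsl_2\oplus\gsl_2$, it can also turn an admissible level into a non-admissible one. Lisse $\cW$-algebras at non-admissible levels were predicted from Argyres--Douglas theories in \cite{XY3}. Let $\mathrm{Vir}_{2,q}$ denote the Virasoro minimal model.

\begin{cor}
Let $q\geq3$ be odd and $a\geq0$. Let $(N,\lambda)$ be either
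$$\big(4(a+1)q+4,\ [(2q)^{2a+2},3,1]\big)\quad\text{or}\quad\big(4(a+1)q-4,\ [(2q)^{2a},2q-1,2q-3]\big).$$
Then the level $k=-(N-2)+\frac N{2q}$ is not admissible for $\gso_N$, and
$$\cW_k(\gso_N,f_\lambda)\cong\mathrm{Vir}_{2,q}\otimes\mathrm{Vir}_{2,q}.$$
In particular, $\cW_k(\gso_N,f_\lambda)$ is lisse and rational.
\end{cor}

\begin{proof}
Take $u=2q$. The partition $[3,1]$ is principal in $\gso_4$, and the shifted level on each $\gsl_2$ factor is $\frac2q$. So $\cB_u(\gso_4,[3,1])\cong\mathrm{Vir}_{2,q}\otimes\mathrm{Vir}_{2,q}$, which is lisse and rational \cite{Wa,DLM}. The first family follows from \eqref{row}, and the second from \eqref{dual} and \eqref{row}. In lowest terms, $k+h^\vee$ has numerator $N/2$. This is less than $h^\vee=N-2$, so $k$ is not admissible.
\end{proof}

\begin{thebibliography}{BMSSS}

\bibitem[AKMPP]{AKMPP} D. Adamovi\'c, V. Kac, P. M\"oseneder Frajria, P. Papi, and O. Per\v{s}e, \emph{Conformal embeddings of affine vertex algebras in minimal $W$-algebras I: structural results}, J. Algebra 500 (2018).

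\bibitem[AMP1]{AMP1} D. Adamovi\'c, P. M\"oseneder Frajria, and P. Papi, \emph{New approaches for studying conformal embeddings and collapsing levels for $W$-algebras}, Int. Math. Res. Not. (2023).

\bibitem[AMP2]{AMP2} D. Adamovi\'c, P. M\"oseneder Frajria, and P. Papi, \emph{On some conjectures about collapsing levels of hook-type and rectangular $\cW$-algebras}, arXiv:2612.03991.

\bibitem[ABS]{ABS} D. Altschuler, M. Bauer, and H. Saleur, \emph{Level-rank duality in non-unitary coset theories}, J. Phys. A 23 (1990).

\bibitem[Ar]{Ar} T. Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res. Not. (2015).

\bibitem[AvEM]{AvEM} T. Arakawa, J. van Ekeren, and A. Moreau, \emph{Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras}, Forum Math. Sigma.

\bibitem[AJM]{AJM} T. Arakawa, C. Jiang, and A. Moreau, \emph{Simplicity of vacuum modules and associated varieties}, J. \'Ec. polytech. Math. 8 (2021).

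\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, and F. Malikov, \emph{Localization of affine $W$-algebras}, Comm. Math. Phys. 335 (2015).

\bibitem[AY]{AY} T. Arakawa and W. Yan, \emph{Polynomial twisted periods and affine vertex algebras}, arXiv:2611.20659.

\bibitem[BMSSS]{BMSSS} C. Beem, M. Martone, M. Sacchi, P. Singh, and J. Stedman, \emph{Simplifying the type $A$ Argyres--Douglas landscape}, preprint (2024).

\bibitem[BMR]{BMR} C. Beem, C. Meneghelli, and L. Rastelli, \emph{Free field realizations from the Higgs branch}, JHEP (2019).

\bibitem[CL1]{CL1} T. Creutzig and A. Linshaw, \emph{Trialities of $\cW$-algebras}, Camb. J. Math. 10 (2022).

\bibitem[CL2]{CL2} T. Creutzig and A. Linshaw, \emph{Trialities of orthosymplectic $\cW$-algebras}, Adv. Math. 409 (2022).

\bibitem[De]{De} P. Deligne, \emph{La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, in Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res. (2007).

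\bibitem[DSK1]{DSK1} A. De Sole and V. Kac, \emph{Finite vs affine $W$-algebras}, Jpn. J. Math. 1 (2006).

\bibitem[DSK2]{DSK2} A. De Sole and V. Kac, \emph{Lie conformal algebra cohomology and the variational complex}, Comm. Math. Phys. 292 (2009).

\bibitem[DLM]{DLM} C. Dong, H. Li, and G. Mason, \emph{Modular-invariance of trace functions in orbifold theory and generalized moonshine}, Comm. Math. Phys. 214 (2000).

\bibitem[Du]{Du} C. Dunkl, \emph{Intertwining operators and polynomials associated with the symmetric group}, Monatsh. Math. 126 (1998).

\bibitem[GJ]{GJ} N. Genra and T. Juillard, \emph{Reduction by stages for affine $W$-algebras}, preprint (2025).

\bibitem[HL]{HL} A. Henderson and A. Licata, \emph{Diagram automorphisms of quiver varieties}, Adv. Math. 267 (2014).

\bibitem[KMP]{KMP} V. Kac, P. M\"oseneder Frajria, and P. Papi, \emph{Invariant Hermitian forms on vertex algebras}, arXiv:2008.13178.

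\bibitem[KRW]{KRW} V. Kac, S. Roan, and M. Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. 241 (2003).

\bibitem[KW1]{KW1} V. Kac and M. Wakimoto, \emph{Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Nat. Acad. Sci. USA 85 (1988).

\bibitem[KW2]{KW2} V. Kac and M. Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. 185 (2004).

\bibitem[KL]{KL} S. Kanade and A. Linshaw, \emph{Universal two-parameter even spin $\cW_\infty$-algebra}, Adv. Math. 355 (2019).

\bibitem[KP]{KP} H. Kraft and C. Procesi, \emph{On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. 57 (1982).

\bibitem[LXY]{LXY} B. Li, D. Xie, and W. Yan, \emph{On low rank 4d $\mathcal N=2$ SCFTs}, JHEP (2023).

\bibitem[LiH]{LiH} H. Li, \emph{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra 96 (1994).

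\bibitem[LiY]{LiY} Y. Li, \emph{Quiver varieties and symmetric pairs}, Represent. Theory 23 (2019).

\bibitem[L]{L} A. Linshaw, \emph{Universal two-parameter $\cW_\infty$-algebra and vertex algebras of type $\cW(2,3,\dots,N)$}, Compos. Math. 157 (2021).

\bibitem[Lo]{Lo} I. Losev, \emph{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Mo]{Mo} Y. Moriwaki, \emph{On classification of conformal vectors in vertex operator algebra and the vertex algebra automorphism group}, J. Algebra 546 (2020).

\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[Wa]{Wa} W. Wang, \emph{Rationality of Virasoro vertex operator algebras}, Int. Math. Res. Not. (1993).

\bibitem[XY1]{XY1} D. Xie and W. Yan, \emph{$W$ algebras, cosets and VOAs for 4d $\mathcal N=2$ SCFTs from M5 branes}, JHEP (2021).

\bibitem[XY2]{XY2} D. Xie and W. Yan, \emph{Schur sector of Argyres--Douglas theory and $W$-algebra}, SciPost Phys. 10 (2021).

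\bibitem[XY3]{XY3} D. Xie and W. Yan, \emph{4d $\mathcal N=2$ SCFTs and lisse $W$-algebras}, JHEP 04 (2021) 271.

\end{thebibliography}

\end{document}
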